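\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newtheorem*{main1*}{Theorems \ref{psp} and \ref{measurable}}
\newtheorem*{main2*}{Theorem \ref{correct}}
\newtheorem*{main3*}{Theorem \ref{alephomega}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\proj}{proj}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\res}{\mathbin\upharpoonright}

\title{A Higher Shelah--Woodin Theorem}
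\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We prove that if $\kappa$ is a strong limit cardinal of countable cofinality above a supercompact cardinal, then in $L(\wp(\kappa))$ every subset of $\kappa^\omega$ has the $\kappa$-perfect set property and the $\omega$-club filter on $\kappa^+$ is an ultrafilter; we show that this model embeds elementarily into every $\kappa$-Solovay model over $V$; and from one supercompact cardinal we obtain a model where $\aleph_\omega$ is a strong limit and $\aleph_{\omega+1}$ is measurable in $L(\wp(\aleph_\omega))$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Sol70}, Robert Solovay collapsed an inaccessible cardinal to $\omega_1$ and found that all sets of reals in the $L(\mathbb R)$ of the extension are regular. Twenty years later, Saharon Shelah and Hugh Woodin \cite{SW} showed that large cardinals make the forcing unnecessary: the true $L(\mathbb R)$ already has the theory of a Solovay model.

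\begin{theorem}[Shelah--Woodin]\label{classical1}
If $\theta$ is supercompact and $G\subseteq\Coll(\omega,{<}\theta)$ is generic over $V$, then $L(\mathbb R)$ and $L(\mathbb R)^{V[G]}$ are elementarily equivalent.
\end{theorem}

By work of Martin, Steel and Woodin \cite{MSt,Woo88}, the same hypothesis yields determinacy in $L(\mathbb R)$. Together with a theorem of Solovay (see \cite[Section 28]{Kan}), this gives the following.

\begin{theorem}\label{classical2}
If there is a supercompact cardinal, then in $L(\mathbb R)$ the club filter on $\omega_1$ is an ultrafilter.
\end{theorem}

The higher analogue of $L(\mathbb R)$ is $L(\wp(\kappa))$, for $\kappa$ an uncountable strong limit cardinal of countable cofinality. This model is $L(V_{\kappa+1})$ when $\beth_\kappa=\kappa$. Dimonte, Poveda and Thei \cite{DPT} carried Solovay's construction over to this setting, and Straffelini and Thei \cite{ST} axiomatised the resulting models as follows.

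\begin{definition}[Straffelini--Thei]\label{Solovay}
Let $V\subseteq W$ be models of \textsf{ZFC} and let $\kappa$ be a strong limit cardinal. Then $L(\wp(\kappa))^W$ is a \emph{$\kappa$-Solovay model} over $V$ if, for every $x\subseteq\kappa$ in $W$,
\begin{itemize}
\item $(\kappa^+)^W$ is inaccessible in $V[x]$;
\item $x\in V[g]$ for some $g\in W$ that is $V$-generic for a $\Sigma$-Příkrý forcing of size at most $\kappa$ in $W$, with $\cof(\kappa)^{V[g]}=\omega$.
\end{itemize}
\end{definition}

They ask whether Theorem \ref{classical1} has a higher version, whether $\kappa^+$ is measurable in $\kappa$-Solovay models, and whether $\aleph_{\omega+1}$ can be measurable in $L(\wp(\aleph_\omega))$ with $\aleph_\omega$ a strong limit \cite[Questions 9.4, 9.2 and 9.6]{ST}. Our main results show that Theorems \ref{classical1} and \ref{classical2} both lift, from a single supercompact cardinal placed \emph{below} $\kappa$.

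\begin{main1*}
Let $\theta$ be supercompact and let $\kappa>\theta$ be a strong limit cardinal of countable cofinality. Then the following hold in $L(\wp(\kappa))$:
\begin{itemize}
\item[(A)] every subset of $\kappa^\omega$ has the $\kappa$-perfect set property;
\item[(B)] the $\omega$-club filter on $\kappa^+$ is a normal ultrafilter, so $\kappa^+$ is measurable.
\end{itemize}
\end{main1*}

\begin{main2*}
Let $L(\wp(\kappa))^W$ be a $\kappa$-Solovay model over $V$, and suppose that some $\theta<\kappa$ is $({<}(\kappa^+)^W)$-supercompact in $V$. Then $L(\wp(\kappa))^W$ satisfies \textup{(A)} and \textup{(B)}. If moreover $\cof(\kappa)^V=\omega$, there is an elementary embedding
\[L(\wp(\kappa))^V\hookrightarrow L(\wp(\kappa))^W\]
fixing every subset of $\kappa$.
\end{main2*}

The cofinality assumption in the last sentence is necessary, as $L(\wp(\kappa))$ computes $\cof(\kappa)$ correctly.

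\begin{main3*}
If a supercompact cardinal is consistent, then it is consistent that $\aleph_\omega$ is a strong limit and $L(\wp(\aleph_\omega))$ satisfies \textup{(A)} and \textup{(B)} for $\kappa=\aleph_\omega$.
\end{main3*}

Let us compare these results with what was known. The theory of $L(V_{\kappa+1})$ was developed under Woodin's axiom $I_0(\kappa)$, which lies far above supercompactness in consistency strength. Under $I_0(\kappa)$, Woodin \cite{Woo11} proved that $\kappa^+$ is measurable in $L(V_{\kappa+1})$, and Cramer \cite{Cramer} proved (A), extending results of Shi and Woodin \cite{Shi}; see \cite{Dim18} for a survey. To our knowledge, weaker large cardinal axioms were only known to imply regularity for sets of low complexity, such as $\Sigma_1$-definable sets with restricted parameters \cite{LM,DIL}. It now turns out that (A) and (B) need no rank-into-rank embedding. They hold in $L(V_{\alpha+1})=L(\wp(\beth_\alpha))$ for every ordinal $\alpha>\theta$ of cofinality $\omega$, beginning with $\alpha=\theta+\omega$.\medskip

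On the forcing side, (A) was shown in \cite{DPT} to be consistent relative to a cardinal that is supercompact up to an inaccessible. Poveda and Thei \cite{PT} proved that scales and approachability fail in that model. They also made $\kappa^+$ measurable in the larger model $L(\wp(\kappa),U)$, by adjoining a ground model measure $U$. A model of (A) at $\aleph_\omega$, due to the same authors, is reported in \cite[Section 9]{ST}, and Dimonte \cite{DimGen} studied $L(\wp(\aleph_\omega))$ under a generic form of $I_0$.\medskip

Shelah \cite{She97} proved that $L(\wp(\kappa))$ satisfies the Axiom of Choice whenever $\kappa$ is a singular strong limit of uncountable cofinality. Above a supercompact cardinal, (B) gives the converse.

\begin{corollary}
Let $\kappa$ be a singular strong limit cardinal above a supercompact cardinal. Then $L(\wp(\kappa))\models\mathsf{AC}$ if and only if $\cof(\kappa)>\omega$.
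\end{corollary}

All our results come from a representation of the sets in $L(\wp(\kappa))$ by only $\kappa$ many highly complete ultrafilters. It plays the role that weakly homogeneous trees play for $L(\mathbb R)$, and that Woodin's $\mathbb U(j)$-representations \cite{Woo11} play under $I_0$. The main new ingredient is its construction, which uses neither iteration trees nor the stationary tower. We attach to each subset of $\kappa$ a sequence of small objects, its type, and we show that a single tower of ultrafilters can certify that an alleged type tells the truth.\medskip

The article is organised as follows. Section 2 collects preliminaries. Types are defined in Section 3, and the representation is built in Section 4. We prove (A) in Section 5 and (B) in Section 6. Section 7 treats generic absoluteness and $\kappa$-Solovay models, Section 8 treats $\aleph_\omega$, and Section 9 lists some open questions.

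\section{Preliminaries on Towers and Sharps}

Our references are \cite{Kan} for large cardinals and \cite[Chapter 1]{Lar} for towers of ultrafilters. We write $[T]$ for the set of infinite branches of a tree $T$ of finite sequences. If $T$ is a tree on a product, $\proj[T]$ is the set of first coordinates of its branches. Recall that $H(\kappa^+)\subseteq L(\wp(\kappa))$, and that $|H(\kappa)|=\kappa$ when $\kappa$ is a strong limit. Ultrafilters are allowed to be principal.

\begin{definition}
A \emph{tower} on a set $Z$ is a sequence $\langle\mu_n:n<\omega\rangle$, where $\mu_n$ is a countably complete ultrafilter on $Z^n$ and restriction maps $\mu_{n+1}$ to $\mu_n$. It is \emph{well-founded} if every sequence of sets $X_n\in\mu_n$ has a \emph{thread}, that is, some $z\in Z^\omega$ with $z\res n\in X_n$ for all $n$.
\end{definition}

It is well known that a tower is well-founded exactly when the direct limit of its ultrapowers is. We shall twice use the following \emph{diagonal convention}. A tuple of sequences of lengths $1,\dots,n$ is read as one sequence of length $n$, by grouping its entries along diagonals. Restriction then deletes the last entry of each sequence in the tuple, and a thread amounts to countably many infinite sequences.

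\begin{definition}
A set $B\subseteq D^\omega$ is \emph{$\gamma$-homogeneous} if there are a tree $\mathcal T$ on $D$ and $\gamma$-complete ultrafilters $\mu_u$ on $Z^{|u|}$, for $u\in\mathcal T$, which cohere under restriction and satisfy
\[B=\{t\in[\mathcal T]:\langle\mu_{t\res n}:n<\omega\rangle\text{ is well-founded}\}.\]
A subset of $H(\kappa)^\omega$ is \emph{$\gamma$-weakly homogeneous} if it is the projection of a $\gamma$-homogeneous subset of $(H(\kappa)\times H(\kappa))^\omega$.
\end{definition}

\begin{lemma}\label{tree}
In this situation, if $\gamma>|D|^\omega$, there is a tree $T$ on $D\times Z$ with $\proj[T]=B$ whose section $T_u$ belongs to $\mu_u$ for $u\in\mathcal T$ and is empty for $u\notin\mathcal T$.
\end{lemma}

\begin{proof}
For each $t\in[\mathcal T]\setminus B$, choose sets $X^t_n\in\mu_{t\res n}$ with no thread. Let $X_u\in\mu_u$ be the intersection of the sets $X^t_{|u|}$ for $t\supseteq u$. Let $T$ consist of the pairs $(u,w)$ with $u\in\mathcal T$ and $w\res n\in X_{u\res n}$ for all $n\le|u|$.
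\end{proof}

If $B$ witnesses that $A$ is weakly homogeneous, we view such a $T$ as a tree on $H(\kappa)\times H(\kappa)\times Z$ and call it a \emph{tree for $A$}. Thus $A=\proj[T]$.\medskip

Next we recall Magidor's reflection property of a supercompact cardinal $\theta$ \cite{Mag}. Let $\alpha>\theta$ have uncountable cofinality. We call $R\prec V_\alpha$ a \emph{Magidor model} if $\theta\in R$, $|R|<\theta$, $R^\omega\subseteq R$, $R\cap\theta$ is an ordinal, and the transitive collapse of $R$ is some $V_{\bar\alpha}$.

\begin{lemma}\label{magidor}
Let $\theta$ be supercompact. Every subset of $V_\alpha$ of size less than $\theta$ is contained in a Magidor model. If $R$ is a Magidor model and $U\in R$ is a $\theta$-complete ultrafilter on $Y$, then
\[U^R:=\{X\cap R:X\in U\cap R\}\]
is an $(R\cap\theta)$-complete ultrafilter on $Y\cap R$. If $f\in R$ maps $U$ to an ultrafilter $E\in R$, then it maps $U^R$ to $E^R$.
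\end{lemma}

\begin{proof}
If $j:V\to M$ witnesses $|V_\alpha|$-supercompactness, then $j''V_\alpha$ is a Magidor model in $M$, and it contains $j(X)=j''X$ as a subset whenever $X\subseteq V_\alpha$ and $|X|<\theta$. This gives the first statement. The collapse of $U$ is an $(R\cap\theta)$-complete ultrafilter in $V_{\bar\alpha}$, hence in $V$, and $U^R$ is a copy of it. The last statement follows by elementarity.
\end{proof}

Finally, we fix notation for sharps. If there is a supercompact cardinal, every set has a sharp. For an uncountable cardinal $\nu$, let
\[\mathfrak S_\nu:=\langle\wp(\nu),\in,\Gamma,\Sigma\rangle,\]
where $\Gamma$ is the graph of Gödel's pairing function on $\nu$ and $\Sigma\subseteq\wp(\nu)$ codes $\wp(\nu)^\sharp$. That is, $\Sigma$ consists of the codes, via $\Gamma$, of the tuples $\langle m,x_1,\dots,x_k\rangle$ such that the $m$-th formula holds in $L(\wp(\nu))$ of $\wp(\nu)$, $x_1,\dots,x_k$ and an increasing sequence of Silver indiscernibles. Every subset of $\wp(\nu)$ in $L(\wp(\nu))$ is definable over $\mathfrak S_\nu$ from a parameter. The theory of $L(\wp(\nu))$ with a constant for $\nu$ can be read off uniformly from the theory of $\mathfrak S_\nu$.

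\begin{lemma}\label{sharps}
The following hold.
\begin{enumerate}
\item Every $\in$-isomorphism between elementary substructures of $\mathfrak S_\nu$ and of $\mathfrak S_{\nu'}$ also preserves $\Gamma$ and $\Sigma$.
\item There is a sentence $\chi$ such that, provably in \textsf{ZFC}, $\langle\wp(\nu),\in,\Gamma,\Sigma'\rangle\models\chi$ if and only if $\Sigma'$ codes $\wp(\nu)^\sharp$.
\item If $V\subseteq W$ and $\mathfrak S_\kappa^V\prec\mathfrak S_\kappa^W$, then the inclusion extends to an elementary embedding from $L(\wp(\kappa))^V$ to $L(\wp(\kappa))^W$.
\end{enumerate}
\end{lemma}

\begin{proof}
These are the usual properties of sharps, proved as for $\mathbb R^\sharp$ in \cite{Sol78}. For a transitive set $X$, the sharp $X^\sharp$ is the unique Ehrenfeucht--Mostowski blueprint over $X$ that is remarkable, has the witness property and is well-founded. All these requirements but the last are first-order over the structure.\medskip

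Well-foundedness passes to elementary substructures, since the term models of the smaller blueprint embed into those of the larger one. So in the transitive collapse $X$ of an elementary substructure of $\mathfrak S_\nu$ the two predicates are Gödel's pairing and the code of $X^\sharp$, which gives (1). Ill-foundedness is witnessed by a countable ordinal together with countably many terms and parameters. Such a witness is coded in $\wp(\nu)$, which gives (2). For (3), map indiscernibles to indiscernibles in increasing order and extend this map along terms.
\end{proof}

\section{Chains and Their Types}

From now on, unless stated otherwise, $\theta$ is a supercompact cardinal and $\kappa>\theta$ is a strong limit cardinal. In this section and the next one the cofinality of $\kappa$ is arbitrary. We treat at once all the strong limits of countable cofinality in $(\theta,\kappa]$, since this will let us handle forcings that singularise $\kappa$.

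\begin{definition}
A \emph{point} is a sequence
\[p=\big\langle\langle\nu_n,\langle y_i\cap\nu_n:i<\omega\rangle\rangle:n<\omega\big\rangle,\]
where the $\nu_n$ are infinite cardinals with $2^{\nu_n}\le\nu_{n+1}$, and each $y_i$ is a subset of $\nu_p:=\sup_n\nu_n$. We let $\mathfrak S_p$ be the expansion of $\mathfrak S_{\nu_p}$ by constants for all the $\nu_n$ and $y_i$. We let $\mathcal P$ be the set of points with $\theta<\nu_0$ and $\nu_p\le\kappa$.
\end{definition}

Notice that $\mathcal P$ is the set of branches of a tree on $H(\kappa)$. We call an elementary substructure $X$ of $\mathfrak S_p$ \emph{closed} if $x\in X$ whenever $x\subseteq\nu_p$ and $x\cap\nu_n\in X$ for all $n$. As $\theta$ is inaccessible, any fewer than $\theta$ elements of $\mathfrak S_p$ lie in a closed elementary substructure of size less than $\theta$.

\begin{definition}
A \emph{chain} is a finite or infinite sequence $s=\langle p,a_1,a_2,\dots\rangle$ where
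\begin{itemize}
\item $p$ is a point;
\item $a_1\subseteq a_2\subseteq\cdots$ are functions whose domains are ordinals below $\theta$;
\item the range of each $a_k$ is a closed elementary substructure of $\mathfrak S_p$.
\end{itemize}
If $s$ is finite, $a_s$ denotes its last function, with $a_{\langle p\rangle}=\varnothing$. The \emph{diagram} $\Delta(s)$ is the theory of $\mathfrak S_p$ with an additional constant, indexed by $\xi$, for each $a_s(\xi)$. We let $\mathcal C$ be the set of finite chains whose point is in $\mathcal P$.
\end{definition}

We attach two ultrafilters to each $s\in\mathcal C$. First, by the strong compactness of $\theta$, fix a $\theta$-complete ultrafilter $U_s$ on the set of one-step extensions of $s$ that is \emph{fine}: if $p$ is the point of $s$ and $x\subseteq\nu_p$, then $x\in\ran(a_{s'})$ for $U_s$-almost all $s'$.\medskip

Second, fix an elementary $\pi:V\to N$ with $\crit(\pi)=\theta$, $\pi(\theta)>2^\kappa$ and $N$ closed under $2^\kappa$-sequences, and put
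\[\phi_s:=\{X\subseteq(V_\theta)^{|s|}:s\in\pi(X)\}.\]
This way of trading a large object for an ultrafilter on $V_\theta$ comes from Woodin's proof that trees become weakly homogeneous after a collapse (see \cite[Chapter 1]{Lar}). Now $s$ is also a chain in $N$, with the same diagram, and $\Delta(s)\in V_\theta$ is fixed by $\pi$. Therefore $\phi_s$ concentrates on the chains $r\in V_\theta$ with $\Delta(r)=\Delta(s)$. In particular, $\phi_s$ determines $\Delta(s)$.

\begin{definition}\label{type}
The \emph{type} of a chain $s\in\mathcal C$ with point $p$ is the infinite sequence $t(s)$ given by
\[t(s)(n):=\big\langle\phi_s,\ p(n),\ \langle a_s(\xi)\cap\nu_n:\xi\in\dom(a_s)\rangle,\ E_n(s)\big\rangle,\]
where $E_n(s)$ is the image of $U_s$ under the map $s'\mapsto t(s')\res n$. We regard $E_n(s)$ as an ultrafilter on the set
\[D(p\res n):=\{t(s'')\res n: s''\in\mathcal C\text{ has a point extending }p\res n\}.\]
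\end{definition}

This is a recursion on $n$, carried out for all $s$ at the same time. It resembles the definition of Fraïssé's back-and-forth types, with ``for almost all'' in place of the usual quantifiers. Its purpose is to make each entry small.

\begin{lemma}\label{small}
If $p\in\mathcal P$ and $n<\omega$, then $D(p\res n)\in H(\nu_p)$.
\end{lemma}

\begin{proof}
We argue by induction on $n$. The last entry of an element of $D(p\res(n+1))$ belongs to
\[V_{\theta+2}\times\{p(n)\}\times\wp(\nu_n)^{<\theta}\times\wp(\wp(D(p\res n))),\]
and $\nu_p$ is a strong limit above $\theta$ and $\nu_n$.
\end{proof}

A \emph{finite type} is a sequence $u=t(s)\res n$ with $s\in\mathcal C$. If $n\ge1$, it determines $\phi_u:=\phi_s$, $\Delta(u):=\Delta(s)$ and $E(u):=E_{n-1}(s)$.\medskip

A \emph{formal type} is an infinite sequence $t$ whose finite initial segments are all finite types. It has a diagram $\Delta(t)$, the common diagram of these segments. The second components of its entries form a point $p_t\in\mathcal P$. The third components cohere, so there is a unique function $a_t$ into $\wp(\nu_{p_t})$ such that the third component of $t(n)$ is $\langle a_t(\xi)\cap\nu_n:\xi\in\dom(a_t)\rangle$ for all $n$. By Lemma \ref{small}, $t\in H(\nu_{p_t})^\omega$.

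\begin{definition}
A formal type $t$ is \emph{sound} if $\Delta(t)$ is the theory of $\mathfrak S_{p_t}$.
\end{definition}

For $p\in\mathcal P$, the type $t(\langle p\rangle)$ is sound. A formal type need not be sound, because its initial segments may come from chains with different points.

\section{Homogeneous Representations}

The following theorem is the core of the article.

\begin{theorem}\label{separation}
Let $D\subseteq H(\kappa)$ have size less than $\theta$, and let $\gamma<\theta$. There is a $\gamma$-homogeneous set $B\subseteq D^\omega$ such that
\begin{itemize}
\item $t(\langle p\rangle)\in B$ whenever $p\in\mathcal P$ and $t(\langle p\rangle)\in D^\omega$;
\item every element of $B$ is a sound formal type.
\end{itemize}
\end{theorem}

\begin{proof}
Take $\alpha$ of uncountable cofinality such that the maps $s\mapsto U_s$ and $s\mapsto t(s)$ belong to $V_\alpha$. By Lemma \ref{magidor}, choose Magidor models $R_0\subseteq R_1\subseteq\cdots$ such that these two maps belong to $R_0$, $D\subseteq R_0$, and the ordinals $\delta_k:=R_k\cap\theta$ satisfy
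\[\gamma<\delta_0\qquad\text{and}\qquad|R_k|<\delta_{k+1}.\]
Notice that $D^\omega\subseteq R_0$.\medskip

For each $k$ and each finite type $u\in R_k$ of length $n\ge1$, we define a $\delta_k$-complete ultrafilter $\mu^k_u$. It concentrates on tuples $\langle u_1,\dots,u_{n-1},r\rangle$, where $u_l$ is a finite type of length $n-l$ and $r\in V_\theta$ is a finite chain. If $n=1$, let $\mu^k_u:=\phi_u$. If $n>1$, let
\[X\in\mu^k_u\iff\{v:X_v\in\mu^{k+1}_v\}\in E(u)^{R_k},\]
where $X_v$ is the section of $X$ at the first coordinate $v$. Here $v$ ranges over finite types of length $n-1$ in $R_k\subseteq R_{k+1}$, so this is a recursion on $n$.\medskip

By elementarity, $u=t(s)\res n$ for some $s\in\mathcal C\cap R_k$. For any such $s$, Lemma \ref{magidor} shows that
\begin{equation}\label{image}
E(u)^{R_k}\text{ is the image of }U_s^{R_k}\text{ under }s'\mapsto t(s')\res(n-1).
\end{equation}
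It follows that, for $n>1$, deleting the last entry of every coordinate maps $\mu^k_u$ to $\mu^k_{u\res(n-1)}$. For $n=2$, this holds because $\phi_{s'}$ restricts to $\phi_s$ whenever $s'$ extends $s$. For $n>2$, it follows from (\ref{image}) and the induction hypothesis at $k+1$.\medskip

Let $\mathcal T$ be the tree of all $t(\langle p\rangle)\res n$, for $p\in\mathcal P$, that lie in $D^{<\omega}$. Under the diagonal convention, the ultrafilters $\mu^0_u$ for $u\in\mathcal T$ cohere under restriction. Let $B$ be the $\gamma$-homogeneous set they define.

\begin{claim}
If $p\in\mathcal P$ and $t(\langle p\rangle)\in D^\omega$, then $t(\langle p\rangle)\in B$.
\end{claim}

\begin{proof}
Let $s_0:=\langle p\rangle$. Since $t(s_0)\in R_0$, also $s_0\in R_0$. Suppose that sets $X^n\in\mu^0_{t(s_0)\res n}$ are given for $n\ge1$. We build chains $s_{k+1}\in R_k$, each a one-step extension of $s_k$, such that for all $n>k$ the section $X^n_k$ of $X^n$ at
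\[\langle t(s_1)\res(n-1),\dots,t(s_k)\res(n-k)\rangle\]
belongs to $\mu^k_{t(s_k)\res(n-k)}$. Suppose $s_k$ has been chosen. By (\ref{image}), for each $n>k+1$ the requirement on $X^n_{k+1}$ is met by $U_{s_k}^{R_k}$-almost every choice of $s_{k+1}$. By countable completeness, one choice meets all of them.\medskip

We now have $X^{k+1}_k\in\phi_{s_k}$ for every $k$. The infinite chain $\bigcup_ks_k$ belongs to $N$, and its initial segment of length $k+1$ is in $\pi(X^{k+1}_k)$. By elementarity there is $r\in(V_\theta)^\omega$ with $r\res(k+1)\in X^{k+1}_k$ for all $k$. The sequences $t(s_1),t(s_2),\dots$ and $r$ form a thread through the sets $X^n$.
\end{proof}

\begin{claim}
Every $t_0\in B$ is sound.
\end{claim}

\begin{proof}
Let $p:=p_{t_0}\in R_0$, with cardinals $\nu_m$ and sets $y_i$, and let $\nu:=\nu_p$. For $n\ge1$, let $X^n$ be the set of tuples $\langle u_1,\dots,u_{n-1},r\rangle$ such that, with $u_0:=t_0\res n$,
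\begin{itemize}
\item[(i)] for $k<n-1$, we have $u_{k+1}\in R_k$, and there are $s\in\mathcal C$ and a one-step extension $s'$ of $s$ with $u_k\subseteq t(s)$ and $u_{k+1}\subseteq t(s')$;
\item[(ii)] for $1\le k<n-1$ and $m<|u_{k+1}|$, every $x\in R_{k-1}\cap\wp(\nu_m)$ occurs in the third component of $u_{k+1}(m)$;
\item[(iii)] $r$ is a chain and $\Delta(r)=\Delta(u_{n-1})$.
\end{itemize}
Then $X^n\in\mu^0_{t_0\res n}$. Indeed, (i) holds almost everywhere by (\ref{image}), and it implies that the second components of each $u_k$ form an initial segment of $p$. For a single $x$, (ii) holds almost everywhere by (\ref{image}) and fineness, and there are at most $|R_{k-1}|<\delta_k$ many $x$ to consider. Finally, (iii) holds for $\phi_{u_{n-1}}$-almost all $r$.\medskip

As $t_0\in B$, these sets have a thread. It consists of formal types $t_1,t_2,\dots$ and an infinite chain $r=\langle\bar p,b_1,b_2,\dots\rangle$ with $\Delta(r\res(k+1))=\Delta(t_k)$ for all $k\ge 0$. Write $\bar\nu_m$ and $\bar y_i$ for the cardinals and sets of $\bar p$. By (i), every $t_k$ has point $p$, and the functions $a_k:=a_{t_k}$ increase with $k$. Put $a:=\bigcup_ka_k$ and $b:=\bigcup_kb_k$. These functions have the same domain.\medskip

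For all $k$ and $m$ there is a chain $s\in\mathcal C$ whose type agrees with $t_k$ up to and including entry $m$. Its diagram is that of $r\res(k+1)$, its point extends $p\res(m+1)$, and $a_s(\xi)\cap\nu_m=a_k(\xi)\cap\nu_m$ for all $\xi$. Hence, for $\xi,\zeta\in\dom(a)$ and $n\le m$,
\begin{align}
a(\xi)\cap\nu_m=a(\zeta)\cap\nu_m&\iff b(\xi)\cap\bar\nu_m=b(\zeta)\cap\bar\nu_m,\label{eq}\\
a(\xi)\cap\nu_m\in a(\zeta)\cap\nu_n&\iff b(\xi)\cap\bar\nu_m\in b(\zeta)\cap\bar\nu_n.\label{in}
\end{align}
By (\ref{eq}), the map $e:b(\xi)\mapsto a(\xi)$ is a well-defined bijection from $\ran(b)$ to $\ran(a)$. For $x,y\subseteq\nu$, we have $x\in y$ if and only if there is $n$ with $x\cap\nu_m\in y\cap\nu_n$ for all $m\ge n$, and likewise at $\bar p$. So, by (\ref{in}), $e$ is an $\in$-isomorphism. The same chains $s$ show that $e(\bar y_i)=y_i$ and $e(\bar\nu_n)=\nu_n$.\medskip

Let $R:=\bigcup_kR_k$. We check that
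\[\ran(a)=R\cap\wp(\nu).\]
By (i), the entries of $t_{k+1}$ lie in $R_k$. Since $R_k^\omega\subseteq R_k$, we get $a_{k+1}\in R_k$. Its domain is then an ordinal below $\delta_k$, so $\ran(a_{k+1})\subseteq R_k$. Conversely, let $x\in R_{k-1}\cap\wp(\nu)$. By (ii), for each $m$ there is $\xi_m$ with $a_{k+1}(\xi_m)\cap\nu_m=x\cap\nu_m$. By (\ref{eq}), the sets $b(\xi_m)\cap\bar\nu_m$ cohere. They belong to $\ran(b_{k+1})$, which is closed, so their union is $b(\xi)$ for some $\xi$. By (\ref{eq}) again, $a(\xi)=x$.\medskip

Now $\mathfrak S_p\in R$, since it is definable from $p$ by Lemma \ref{sharps}(2). So $\ran(a)$ is an elementary substructure of $\mathfrak S_p$. Also $\ran(b)$ is an elementary substructure of $\mathfrak S_{\bar p}$, because $r$ is a chain. By Lemma \ref{sharps}(1), $e$ is an isomorphism between these two structures. Therefore the theory of $\mathfrak S_p$ equals the theory of $\mathfrak S_{\bar p}$, which is $\Delta(r\res1)=\Delta(t_0)$.
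\end{proof}

The two claims prove the theorem.
\end{proof}

Theorem \ref{separation} only speaks of sets $D$ of size less than $\theta$. We reach $H(\kappa)$ by moving $\theta$ above $\kappa$. Call an elementary embedding $j:V\to M$ \emph{suitable} if $\crit(j)=\theta$, $j(\theta)>2^\kappa$ and $M$ is closed under $2^\kappa$-sequences. Then $M$ contains every subset of $H(\kappa^+)$ and has the same $L(\wp(\kappa))$ as $V$.

\begin{definition}
A set $A\subseteq\mathcal P$ is \emph{$\gamma$-representable} if it is the projection of a $\gamma$-homogeneous set $B\subseteq(H(\kappa)\times H(\kappa))^\omega$ such that $z\in H(\nu_p)^\omega$ for all $(p,z)\in B$.
\end{definition}

For a formula $\varphi$ in the language of $\mathfrak S_\kappa$, with variables among $v_0,v_1,\dots$, let
\[A_\varphi:=\{p\in\mathcal P:\mathfrak S_{\nu_p}\models\varphi[y_0,y_1,\dots]\}.\]

\begin{theorem}\label{representation}
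Let $j:V\to M$ be suitable and let $\gamma<j(\theta)$. Then every $A_\varphi$ is $\gamma$-representable in $M$.
\end{theorem}

\begin{proof}
By elementarity, Theorem \ref{separation} holds in $M$ for $j(\theta)$, $j(\kappa)$ and the image of the map $s\mapsto t(s)$. Apply it to $D:=j''H(\kappa)$, which has size $\kappa<j(\theta)$ in $M$, and let $B$ be the resulting set. We have $j\res H(\kappa)\in M$, and $j(t)=j\circ t$ for $t\in H(\kappa)^\omega$. Hence
\[B':=\{t\in H(\kappa)^\omega:j(t)\in B\}\]
is $\gamma$-homogeneous in $M$. By elementarity, every $t\in B'$ is a sound formal type in $V$. By elementarity and Lemma \ref{small}, $t(\langle p\rangle)\in B'$ for all $p\in\mathcal P$. So $A_\varphi$ is the projection of
\[\{(p_t,t):t\in B'\text{ and }\varphi(y_0,y_1,\dots)\in\Delta(t)\}.\]
This set is $\gamma$-homogeneous in $M$, because $t\res n$ determines $p_t\res n$ and $t(0)$ determines $\Delta(t)$. We have already seen that $t\in H(\nu_{p_t})^\omega$.
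\end{proof}

\begin{corollary}\label{weakhom}
Suppose $\cof(\kappa)=\omega$. Let $j:V\to M$ be suitable and let $\gamma<j(\theta)$. Then every $A\subseteq H(\kappa)^\omega$ in $L(\wp(\kappa))$ is $\gamma$-weakly homogeneous in $M$.
\end{corollary}

\begin{proof}
Fix cardinals $\nu_n>\theta$ cofinal in $\kappa$ with $2^{\nu_n}\le\nu_{n+1}$, and a bijection $c:H(\kappa)\to\kappa$. Code $x\in H(\kappa)^\omega$ by the set $y_x$ of Gödel codes of the pairs $\langle\nu_n,c(x(n))\rangle$. Then $y_x\cap\nu_n$ depends only on $x\res n$. There are $\varphi$ and $y\subseteq\kappa$ such that $x\in A$ if and only if $\mathfrak S_\kappa\models\varphi[y_x,y]$. Let $p_x$ be the point given by the $\nu_n$ and the sets $y_x,y,\varnothing,\varnothing,\dots$. Then $A=\{x:p_x\in A_\varphi\}$ and $p_x\res n$ depends only on $x\res n$, so the ultrafilters for $A_\varphi$ pull back to $A$.
\end{proof}

\section{The Perfect Set Property}

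In this section and the next one we assume that $\cof(\kappa)=\omega$, and we fix cardinals $\nu_n>\theta$ cofinal in $\kappa$ with $2^{\nu_n}\le\nu_{n+1}$. The space $\kappa^\omega$ carries the product of the discrete topologies.

\begin{definition}
A non-empty closed set $P\subseteq\kappa^\omega$ is \emph{$\kappa$-perfect} if each open set meeting $P$ meets it in at least $\kappa$ points. A set has the \emph{$\kappa$-perfect set property} if it has size at most $\kappa$ or has a $\kappa$-perfect subset.
\end{definition}

The argument below is the familiar derivative of Mansfield and Solovay. Compare its use for $\mathbb U(j)$-representable sets in \cite{Shi}.

\begin{theorem}\label{psp}
In $L(\wp(\kappa))$, every $A\subseteq\kappa^\omega$ has the $\kappa$-perfect set property.
\end{theorem}

\begin{proof}
Both alternatives are witnessed by elements of $H(\kappa^+)$, so we may work in $M$, where $j:V\to M$ is suitable. There $A$ is $(2^\kappa)^+$-weakly homogeneous. Let $\langle\mu_u:u\in\mathcal T\rangle$ witness this, and let $T$ be a tree for $A$.\medskip

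For a subtree $T'\subseteq T$ and $\tau\in T'$, let $S(T',\tau)$ be the tree of first coordinates of the nodes of $T'$ comparable with $\tau$. Let $T^0:=T$, let
\[T^{\beta+1}:=\{\tau\in T^\beta:|S(T^\beta,\tau)|=\kappa\},\]
and take intersections at limits. Let $T^\infty$ be the eventual value.\medskip

Suppose that $T^\infty\neq\varnothing$. Then for every $n$, each node of $T^\infty$ has $\nu_n$ many extensions in $T^\infty$ of a common length and with distinct first coordinates. Choosing such extensions at the $n$-th step of a recursion, we get a family of branches of $T$ indexed by $\prod_n\nu_n$. Their first coordinates form a $\kappa$-perfect subset of $A$.\medskip

Suppose that $T^\infty=\varnothing$. For $\tau\in T^\beta\setminus T^{\beta+1}$, let $S_\tau:=S(T^\beta,\tau)$, a tree of size less than $\kappa$. Along any branch of $T$ the stage of removal is non-increasing, hence eventually constant. So the first coordinate of the branch lies in $[S_\tau]$ for all sufficiently long $\tau$ on it. The map $\tau\mapsto S_\tau$ takes at most $2^\kappa$ values. Thus for each $u\in\mathcal T$ there is a tree $S^u$ with $S_{(u,w)}=S^u$ for $\mu_u$-almost all $w$. Given $x\in A$, take a well-founded tower witnessing this, and a thread through these sets of measure one. It shows that $x\in[S^u]$ for some $u$. As $|\mathcal T|\le\kappa$ and $|[S^u]|<\kappa$, we conclude that $|A|\le\kappa$.
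\end{proof}

\section{Measurability of the Successor}

The \emph{$\omega$-club filter} on $\kappa^+$ is generated by the sets $\{\beta\in C:\cof(\beta)=\omega\}$ for $C\subseteq\kappa^+$ a club. When it is computed in $L(\wp(\kappa))$, the clubs must belong to that model. We first obtain winning strategies in a covering game, and then use them to produce such clubs. Write $\mathcal R:=H(\kappa)^\omega$.

\begin{definition}
Let $A\subseteq\kappa^+\times\mathcal R$ and let $\eta$ be an ordinal. In round $n$ of the game $G(A,\eta)$, player I plays $b_n\in[\eta]^{<\kappa}$, and player II answers with $e_n\in[\eta]^{<\kappa}$ and $x(n)\in H(\kappa)$, where $e_0\subseteq e_1\subseteq\cdots$. Player II wins if
\[\textstyle\bigcup_nb_n\subseteq\bigcup_ne_n\qquad\text{and}\qquad\big(\otp(\bigcup_ne_n),x\big)\in A.\]
We call $A$ \emph{total} if for each $\beta<\kappa^+$ there is $x$ with $(\beta,x)\in A$.
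\end{definition}

\begin{lemma}\label{game}
Let $A\in L(\wp(\kappa))$ be total and let $j:V\to M$ be suitable. Then, in $M$, player II has a winning strategy in $G(A,\eta)$ for every $\eta$.
\end{lemma}

\begin{proof}
Work in $M$. The existence of a counterexample $\eta$ is a $\Sigma_2$ statement about $A$ and $\kappa$, and $j(\theta)$ is supercompact. So we may assume that $\eta<j(\theta)$.\medskip

To the sets $e_n$ we associate $w\in\mathcal R$, where $w(n)$ records $\otp(e_n)$ and the positions that $e_{n-1}$ occupies inside $e_n$. Thus $w$ describes a direct system of ordinals with limit $\otp(\bigcup_ne_n)$. Let $A^*$ be the set of pairs $(w,x)$ such that $w$ describes such a system, its limit is a well-order of some type $\beta$, and $(\beta,x)\in A$. By Corollary \ref{weakhom}, $A^*$ is $\gamma$-weakly homogeneous for some $\gamma>2^\kappa+|\eta|^\kappa$. Fix ultrafilters witnessing this, and a tree $T$ for $A^*$.\medskip

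We follow Martin's method of auxiliary games. In round $n$ of the auxiliary game, II also plays $z(n)$, $h(n)$ and a function $m_n:b_n\to\omega$. She wins if $((w,x),z,h)$ is a branch of $T$ and $\xi\in e_{m_n(\xi)}$ for all $n$ and $\xi\in b_n$. This game is closed, hence determined, and a winning strategy for II in it yields one in $G(A,\eta)$.\medskip

Suppose instead that I has a winning strategy $\sigma$. Fix the first $n$ moves of II other than $h\res n$, and suppose that $((w,x),z)\res n$ indexes an ultrafilter. By $\gamma$-completeness, the next move of $\sigma$ is the same for almost all $h\res n$. Let $\sigma^*$ be the function giving this move. Take elementary submodels $Y_n$ of a large $H(\vartheta)$, of size less than $\kappa$, with $\sigma^*,\eta,\kappa\in Y_0$, $H(\nu_n)\subseteq Y_n$ and $Y_n\cup\{Y_n\}\subseteq Y_{n+1}$. Let $Y:=\bigcup_nY_n$ and $e_n:=Y_n\cap\eta\in Y$, and let $w$ be the associated sequence. As $A$ is total, there are $x$ and $z$ such that the tower indexed by $((w,x),z)$ is well-founded.\medskip

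Let II play $e_n$, $x(n)$ and $z(n)$ against $\sigma^*$, with $m_n(\xi)$ the least $m$ such that $\xi\in e_m$. By induction, all moves belong to $Y$. Indeed, since $H(\kappa)\subseteq Y$, from $b_n\in Y$ we get that $b_n\subseteq Y$ and that every function from $b_n$ to $\omega$ is in $Y$. Finally, take a thread $h$ through the sections of $T$ and the sets on which $\sigma$ agrees with $\sigma^*$. This gives a run that follows $\sigma$ and is won by II, a contradiction.
\end{proof}

A \emph{$\theta$-tower} is a well-founded tower $F=\langle F_n:n<\omega\rangle$ of $\theta$-complete ultrafilters on the set $Z=H(\kappa)$. We write $j_F:V\to M_F$ for the direct limit of its ultrapower embeddings. It is continuous at ordinals of cofinality $\omega$. Each $F_n$ concentrates on some $H(\nu_m)^n$, so we may regard $F$ as an element of $\mathcal R$. The set $\mathcal W\subseteq\mathcal R$ of all $\theta$-towers is then definable over $H(\kappa^+)$.\medskip

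Given $\xi<\kappa^+$, write $\xi$ as an increasing union of sets $\Xi_m$ of size less than $\kappa$. Let $\mathcal F_m(\xi)$ be the set of functions from $H(\nu_m)^n$ to $\Xi_m$, for $n\le m$. It has size less than $\kappa$. By countable completeness, every ordinal below $j_F(\xi)$ is represented by a function in $\bigcup_m\mathcal F_m(\xi)$. Hence $j_F(\xi)<\kappa^+$, and the map $(F,\xi)\mapsto j_F(\xi)$ belongs to $L(\wp(\kappa))$.

\begin{lemma}\label{products}
Let $E$, $F$ and $F^k$, for $k<\omega$, be $\theta$-towers.
\begin{enumerate}
\item There is a $\theta$-complete ultrafilter $\tilde F$ on $\mathcal R$ which restricts to each $F_n$.
\item The Fubini products $E_n\times F_n$ form a $\theta$-tower $E\times F$, and $j_{E\times F}=j_E\circ j_F$.
\item There is a $\theta$-tower $F^*$ with $j_{F^*}(\theta)=\sup_k\,(j_{F^0}\circ\dots\circ j_{F^k})(\theta)$.
\end{enumerate}
\end{lemma}

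\begin{proof}
The sets of threads through sequences $X_n\in F_n$ generate a proper $\theta$-complete filter, so (1) follows from strong compactness. For (2), the direct limit given by $E\times F$ is the ultrapower of $M_E$ by $j_E(F)$, and $j_E(j_F)\circ j_E=j_E\circ j_F$.\medskip

For (3), let $F^*_n:=F^0_n\times F^1_{n-1}\times\dots\times F^{n-1}_1$, with the diagonal convention. Given sets $X_n\in F^*_n$, we find a thread by choosing elements of $\mathcal R$ one after another. The $k$-th is chosen, using the countable completeness of $\tilde F^k$, so that all the resulting sections still have measure one. Thus $F^*$ is well-founded. Its ultrapower is the direct limit of the linear iteration of $V$ by the images of $F^0,F^1,\dots$. The first $k+1$ steps of this iteration compose to $j_{F^0}\circ\dots\circ j_{F^k}$, and the later steps move no ordinal below the image of $\theta$ under this map. The formula follows.
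\end{proof}

The next definition uses a hull that has only $\kappa$ many ordinals below $j(\theta)$, yet contains $j''X$ for every $X$ of size less than $\kappa$. A related counting argument gives instances of Chang's conjecture from supercompactness \cite{Hay}.

\begin{definition}
A \emph{frame} is a pair $(j,d)$, with $j:V\to M$ suitable and $d\in j(\mathcal R)$, such that the hull
\[\mathcal H:=\{j(f)(d\res n):f\in V,\ n<\omega\}\prec M\]
contains $\kappa$ and each $j\res H(\nu_n)$. Its \emph{tower} is the $\theta$-tower $E$ given by
\[E_n:=\{X\subseteq H(\kappa)^n:d\res n\in j(X)\}.\]
\end{definition}

Any countably many elements of $j(H(\kappa))$ can be listed in the sequence $d$ of a frame. This applies in particular to elements and subsets of $H(\kappa^+)$. The transitive collapse of $\mathcal H$ is $M_E$, so $j_E(\xi)=\otp(\mathcal H\cap j(\xi))$. Using the maps $j\res H(\nu_n)$, we see that $\kappa\subseteq\mathcal H$ and that $j''X\in\mathcal H$ whenever $|X|<\kappa$. Consequently, every element of $\mathcal H$ of size at most $\kappa$ is a subset of $\mathcal H$.

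\begin{lemma}\label{run}
Let $(j,d)$ be a frame with hull $\mathcal H$ and tower $E$, and let $\xi<\kappa^+$. Suppose that $\tau\in\mathcal H$ is, in $M$, a winning strategy for II in $G(A,j(\xi))$. Then there is a run following $\tau$, with $b_0=\varnothing$ and all moves in $\mathcal H$, whose outcome $x$ satisfies $(j_E(\xi),x)\in A$.
\end{lemma}

\begin{proof}
Let I play $b_0:=\varnothing$ and
\[b_{m+1}:=\{j(f)(d\res n):f\in\mathcal F_m(\xi),\ n\le m,\ d\res n\in\dom(j(f))\}.\]
These sets have size less than $\kappa$ and their union is $\mathcal H\cap j(\xi)$. They belong to $\mathcal H$ because $j''\mathcal F_m(\xi)$ does. So the answers of $\tau$ belong to $\mathcal H$ as well, and thus $e_n\subseteq\mathcal H$. The run is in $M$, hence II wins it. Therefore $\bigcup_ne_n=\mathcal H\cap j(\xi)$, which has order type $j_E(\xi)$.
\end{proof}

The following lemma replaces an appeal to the Axiom of Choice inside $L(\wp(\kappa))$.

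\begin{lemma}[Coding Lemma]\label{coding}
There is a sequence $\langle\mathcal W_\rho:\rho<\kappa^+\rangle\in L(\wp(\kappa))$ of subsets of $\mathcal W$ such that
\begin{enumerate}
\item $\sup\{j_F(\xi):F\in\mathcal W_\rho\}<\kappa^+$ for all $\rho,\xi<\kappa^+$;
\item for each $\xi<\kappa^+$ there are $\rho<\kappa^+$ and $F\in\mathcal W_\rho$ with $j_F(\theta)>\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A:=\{(\beta,F):F\in\mathcal W,\ j_F(\theta)>\beta\}$. This set is total. Indeed, if the hull of a frame contains $\beta<\kappa^+$, then it includes $\beta+1$, so its tower $E$ has $j_E(\theta)>\beta$. Now fix a frame $(j,d)$, with hull $\mathcal H$ and tower $E$, such that $d(0)=\mathcal W$ and $A\in\mathcal H$.\medskip

Call a tree $Q$ on $H(\kappa)\times V_\theta$ \emph{safe} if $\bar x\in u(0)$ for every branch $(u,\bar x)$ of $Q$. Let $Q^*\subseteq H(\kappa)$ be the set of pairs $(u,\bar x)$ such that $u$ is a non-empty finite sequence, $\bar x\in(V_\theta)^\omega\setminus u(0)$ and $(u,\bar x\res|u|)\in Q$. We order $Q^*$ by proper extension of $u$, with $\bar x$ fixed. Then $Q$ is safe exactly when $Q^*$ is well-founded. Let $\mathcal W_\rho$ be the set of $x\in\mathcal R$ for which there is a tree $Q$ such that
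\begin{itemize}
\item some function $h:H(\kappa)\to\rho$ strictly decreases along $Q^*$;
\item $(d,x)$ is a branch of $j(Q)$.
\end{itemize}
In this case $j(Q)$ is safe in $M$, so $x\in d(0)=\mathcal W$. Put
\[O:=\{(q,v)\in H(\kappa)\times H(\kappa)^{<\omega}:(d\res|v|,v)\in j(q)\}.\]
The second requirement says that for every $n$ there is $m$ with $(Q\cap H(\nu_m),x\res n)\in O$. So the sequence of the sets $\mathcal W_\rho$ is definable over $H(\kappa^+)$ with parameters, and it belongs to $L(\wp(\kappa))$.\medskip

For (1), we first observe that $\mathcal W_\rho=\proj[S]$ for a tree $S$ of size at most $\kappa$. Write $\rho$ as an increasing union of sets $P_m$ of size less than $\kappa$. A branch of $S$ lists the following data:
\begin{itemize}
\item the entries of $x$ and the sets $Q\cap H(\nu_m)$;
\item for each $n$, a number $m$ with $(Q\cap H(\nu_m),x\res n)\in O$;
\item the pieces $h\cap(H(\nu_m)\times P_m)$;
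\item for each $m$, a function telling for every $v\in H(\nu_m)$ in which piece $h(v)$ will appear.
\end{itemize}
There are $\kappa$ many possibilities for each item, and any violation of the requirements is visible at a finite stage. So $S$ is as claimed.\medskip

We now argue as in the Kunen--Martin theorem. Consider the pairs $(\sigma,\langle f_0,\dots,f_l\rangle)$, with $\sigma\in S$ and $f_i\in\bigcup_m\mathcal F_m(\xi)$, such that the ultrafilters listed by $\sigma$ witness that $f_0,\dots,f_l$ represent a strictly decreasing sequence of ordinals. Order these pairs by proper extension in both coordinates. An infinite sequence of extensions would give a tower in $\mathcal W_\rho$ with an ill-founded ultrapower. So this order is well-founded, and its rank is less than $\kappa^+$ because its size is at most $\kappa$. For each $F\in\mathcal W_\rho$, the non-empty decreasing sequences from $j_F(\xi)$ can be mapped into it preserving extension. This proves (1).\medskip

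For (2), Lemma \ref{game} and elementarity give a strategy $\tau\in\mathcal H$ which is winning for II in $G(A,j(\xi))$ in $M$. By Lemma \ref{run}, some run following $\tau$ has all its moves in $\mathcal H$ and produces $F\in\mathcal W$ with $j_F(\theta)>j_E(\xi)\ge\xi$. Arrange the positions following $\tau$ as a tree $T\in\mathcal H$ with $\proj[T]\subseteq\mathcal W$ in $M$, and let $(F,w)$ be the branch given by this run. Write
\[T=j(\bar T)(d\res m)\qquad\text{and}\qquad w\res n=j(f_n)(d\res m_n).\]
Consider the pairs $(u,\bar x)\in\mathcal R\times(V_\theta)^\omega$ such that $\proj[\bar T(u\res m)]\subseteq u(0)$ and the nodes $(\bar x\res n,f_n(u\res m_n))$, for $n<\omega$, form a branch of $\bar T(u\res m)$. These pairs form a closed set, so they are the branches of a tree $Q$. This tree is safe, and $(d,F)$ is a branch of $j(Q)$ by elementarity. Hence $F\in\mathcal W_\rho$ for some $\rho<\kappa^+$.
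\end{proof}

\begin{corollary}\label{club}
There is a club $C\subseteq\kappa^+$ in $L(\wp(\kappa))$ such that every $\beta\in C$ of cofinality $\omega$ equals $j_F(\theta)$ for some $\theta$-tower $F$.
\end{corollary}

\begin{proof}
Let $C$ be the set of limit ordinals above $\theta$ closed under the two functions given by Lemma \ref{coding}, namely the supremum in (1) and the least $\rho$ in (2). If $\beta\in C$ has cofinality $\omega$, choose towers $F^k\in\bigcup_{\rho<\beta}\mathcal W_\rho$ with $\sup_kj_{F^k}(\theta)=\beta$. Each $j_{F^k}$ maps $\beta$ into $\beta$, so the tower $F^*$ of Lemma \ref{products}(3) has $j_{F^*}(\theta)=\beta$.
\end{proof}

\begin{theorem}\label{measurable}
In $L(\wp(\kappa))$, the $\omega$-club filter on $\kappa^+$ is a normal ultrafilter.
\end{theorem}

\begin{proof}
Let $S\subseteq\kappa^+$ be in $L(\wp(\kappa))$, and consider the total set
\[A:=\{(\beta,x)\in\kappa^+\times\mathcal R:\beta\in S\leftrightarrow x(0)=1\}.\]
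Fix a frame $(j,d)$, with hull $\mathcal H$ and tower $E$, such that $A\in\mathcal H$. By Lemma \ref{game} there is $\tau\in\mathcal H$ which is, in $M$, a winning strategy for II in $G(A,j(\theta))$. Let $\varepsilon$ be the value $x(0)$ with which $\tau$ answers $b_0=\varnothing$.

\begin{claim}
For every $\theta$-tower $F$, we have $j_E(j_F(\theta))\in S$ if and only if $\varepsilon=1$.
\end{claim}

\begin{proof}
Let $l:M\to M'$ be the ultrapower of $M$ by $j(\tilde F)$, and let $c$ be the element represented by the identity. As $j(\tilde F)$ is $j(\theta)$-complete in $M$, the map $l$ is the identity on $j(V_\theta)$ and $j':=l\circ j$ is suitable. Put $d'(n):=\langle l(d(n)),c(n)\rangle$. The hull of $(j',d')$ includes $l''\mathcal H$, and $l(j\res H(\nu_n))=j'\res H(\nu_n)$. So $(j',d')$ is a frame, and its tower is $E\times F$.\medskip

The strategy $l(\tau)$ belongs to this hull. It is winning in $G(A,j'(\theta))$ in $M'$, and it answers $\varnothing$ with the value $\varepsilon$. By Lemma \ref{run}, there is $x$ with $x(0)=\varepsilon$ and $(j_{E\times F}(\theta),x)\in A$. Now apply Lemma \ref{products}(2).
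\end{proof}

Let $C$ be as in Corollary \ref{club}, and let $C'\in L(\wp(\kappa))$ be the club of those $\beta\in C$ that are closed under $j_E$. If $\beta\in C'$ has cofinality $\omega$, then $\beta=j_E(\beta)=j_E(j_F(\theta))$ for some $F$. By the claim, either all these ordinals are in $S$ or none is. So the $\omega$-club filter of $L(\wp(\kappa))$ is an ultrafilter there. It must then be the restriction to $L(\wp(\kappa))$ of the $\omega$-club filter of $V$, and hence it is $\kappa^+$-complete and normal.
\end{proof}

\section{Correctness of Higher Solovay Models}

We return to a strong limit $\kappa>\theta$ of arbitrary cofinality. We prove a generic absoluteness theorem for the following class of extensions, which is close to the classes used for the same purpose under $I_0$ \cite{Shi,Dim18}.

\begin{definition}
A set-generic extension $V[g]$ is \emph{$\kappa$-tame} if
\begin{itemize}
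\item it has no new bounded subsets of $\kappa$, and $\cof(\kappa)^{V[g]}=\omega$;
\item in $V[g]$, every function from $\kappa$ to the ordinals is the union of countably many functions belonging to $V$.
\end{itemize}
\end{definition}

If $\cof(\kappa)=\omega$, then $V$ itself is $\kappa$-tame. The next lemma is all we need to know about $\Sigma$-Příkrý forcing.

\begin{lemma}\label{prikry}
Every extension by a $\Sigma$-Příkrý forcing, with $\sup\Sigma=\kappa$, in which $\kappa$ has cofinality $\omega$ is $\kappa$-tame.
\end{lemma}

\begin{proof}
No bounded subsets of $\kappa$ are added by \cite[Lemma 2.10]{PRS}, and the second clause is \cite[Lemma 3.3]{DPT}. See also \cite[Lemmas 3.3 and 5.6]{ST}.
\end{proof}

In a $\kappa$-tame extension $V[g]$, let $\mathcal P^g$ be the set of points with $\theta<\nu_0$ and $\nu_p=\kappa$. The following version of the Martin--Solovay construction \cite{MSo} uses no large cardinal property of $\theta$.

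\begin{lemma}\label{ms}
Let $\gamma>2^\kappa$, let $A\subseteq\mathcal P$ be $\gamma$-representable, and let $T$ be a tree for $A$ coming from such a representation. There is a tree $S$ with $\proj[S]\cap A=\varnothing$ such that
\[\mathcal P^g\subseteq\proj[T]\cup\proj[S]\]
holds in every $\kappa$-tame extension $V[g]$ by a poset of size less than $\gamma$.
\end{lemma}

\begin{proof}
Let $\langle\mu_u:u\in\mathcal T\rangle$ be the representation. For a point $p$, let $\mathcal T_p$ be the set of $v$ with $(p\res|v|,v)\in\mathcal T$. For $v\subseteq v'$ in $\mathcal T_p$, let $k_{v,v'}$ be the canonical embedding between the corresponding ultrapowers of $V$. Fix a sufficiently large ordinal $\eta$. Let $S$ be the tree of attempts to build
\begin{itemize}
\item a point $p\in\mathcal P$;
\item partial functions $f_0\subseteq f_1\subseteq\cdots$ from $H(\kappa)^{<\omega}$ to $\eta$, whose union $f$ satisfies $f(v')<k_{v,v'}(f(v))$ whenever $v\subsetneq v'$ are in $\mathcal T_p\cap\dom(f)$;
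\item functions $m_n:H(\nu_n)^{<\omega}\to\omega$ with $v\in\dom(f_{m_n(v)})$ for all $v$.
\end{itemize}
Given a branch of $S$, the function $f$ shows that the tower indexed by $(p,z)$ is ill-founded for every $z\in[\mathcal T_p]\cap H(\nu_p)^\omega$. So $p\notin A$.\medskip

Now work in $V[g]$ and let $p\in\mathcal P^g\setminus\proj[T]$. The section of $T$ along $p$ is a well-founded tree of pairs $(v,w)$. Let $v\in\mathcal T_p$. By the Lévy--Solovay theorem, the function sending $w$ to the rank of $(v,w)$ agrees on a set of measure one with a function in $V$. Let $f(v)$ be the ordinal that this function represents, and let $f(v):=0$ for $v\notin\mathcal T_p$. Then $f$ satisfies the required inequalities. By tameness, $f$ is the union of an increasing sequence of functions $f_n\in V$. Let $m_n(v)$ be the least $m$ with $v\in\dom(f_m)$. Each $m_n$ is coded by a bounded subset of $\kappa$, so it belongs to $V$. Hence $p\in\proj[S]$.
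\end{proof}

\begin{theorem}\label{absoluteness}
Let $\theta$ be supercompact, let $\kappa>\theta$ be a strong limit, and let $V[g]\subseteq V[h]$ be $\kappa$-tame extensions of $V$. Then
\begin{enumerate}
\item $\mathfrak S_\kappa^{V[g]}\prec\mathfrak S_\kappa^{V[h]}$;
\item $\mathfrak S_\kappa^{V[g]}$ satisfies every sentence that holds in $\mathfrak S_\nu^V$ for all strong limits $\nu\in(\theta,\kappa]$ with $\cof(\nu)^V=\omega$.
\end{enumerate}
In particular, $L(\wp(\kappa))^{V[g]}$ satisfies \textup{(A)} and \textup{(B)}.
\end{theorem}

\begin{proof}
Take a regular $\gamma>2^\kappa$ with both posets in $H(\gamma)$, and a suitable $j:V\to M$ with $j(\theta)>\gamma$ and $M^\gamma\subseteq M$. Then $M[g]$ is closed under $\kappa$-sequences in $V[g]$. So it is a $\kappa$-tame extension of $M$ with the same $\wp(\kappa)$ as $V[g]$, and likewise for $h$. We use Lemma \ref{ms} over $M$.\medskip

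If $A$ is $\gamma$-representable in $M$, with tree $T$, let $A^g:=\mathcal P^g\cap\proj[T]$, computed in $M[g]$. Suppose that $A\subseteq A'$ are both representable, and let $S'$ be given by Lemma \ref{ms} for $A'$. An element of $A^g\setminus(A')^g$ would lie in $\proj[T]\cap\proj[S']$. By the absoluteness of well-foundedness, this intersection would be non-empty in $M$, which it is not. Hence $A^g\subseteq(A')^g$. In particular, $A^g$ does not depend on the representation or on the tree.\medskip

We can therefore compute $A^g$ from convenient representations.
\begin{itemize}
\item The set $\mathcal P$ is represented by principal ultrafilters, and its extension is $\mathcal P^g$.
\item A union of two representable sets is represented by letting the witness choose between the two trees. So $(A\cup A')^g=A^g\cup(A')^g$.
\item Let $\exists_iA$ be the set of points that differ from some $q\in A$ at most in the set $y_i$. It is represented by making $q$ part of the witness. So $(\exists_iA)^g=\exists_i(A^g)$.
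\item Disjoint representable sets have disjoint extensions, again by the absoluteness of well-foundedness.
\end{itemize}
By Theorem \ref{representation}, all the sets $A_\varphi$ are $\gamma$-representable in $M$. It follows that
\begin{equation}\label{tarski}
A^g_{\neg\varphi}=\mathcal P^g\setminus A^g_\varphi,\qquad A^g_{\varphi\vee\psi}=A^g_\varphi\cup A^g_\psi,\qquad A^g_{\exists v_i\varphi}=\exists_iA^g_\varphi.
\end{equation}

Let $\varphi$ be an atomic formula in $=$, $\in$ or $\Gamma$, or the negation of one. Its truth at a point $p$ is expressed by quantifiers over $\omega$ applied to properties of the sequences $p\res n$, as we saw for $\in$ in Section 4. So a single tree projects to the set of points where $\varphi$ fails, both in $M$ and in $M[g]$. By absoluteness, $\varphi$ holds at every point of $A^g_\varphi$. Applying this also to $\neg\varphi$, we see that $A^g_\varphi$ is exactly the set of points of $\mathcal P^g$ satisfying $\varphi$.\medskip

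Similarly, there are no $p\in A^g_{\Sigma(v_i)}$ and $q\in A^g_{\neg\Sigma(v_k)}$ with the same cardinals $\nu_n$ such that the $i$-th set of $p$ equals the $k$-th set of $q$, because no such pair exists in $M$. Fix the sequence $\langle\nu_n:n<\omega\rangle$ of some point of $\mathcal P^g$, and consider only points with this sequence. Then there is $\Sigma'\subseteq\wp(\kappa)^{V[g]}$ such that $p\in A^g_{\Sigma(v_i)}$ if and only if $y_i\in\Sigma'$. By (\ref{tarski}) and induction on $\varphi$,
\[p\in A^g_\varphi\iff\langle\wp(\kappa)^{V[g]},\in,\Gamma,\Sigma'\rangle\models\varphi[y_0,y_1,\dots].\]

For a sentence $\varphi$ as in (2) we have $A_\varphi=\mathcal P$, so $\varphi$ holds in this structure. This applies to the sentence $\chi$ of Lemma \ref{sharps}(2), so the structure is $\mathfrak S_\kappa^{V[g]}$, and (2) follows. The same trees and the same $\nu_n$ describe $\mathfrak S_\kappa^{V[h]}$. As membership in the projection of a tree is absolute, (1) follows. The last statement is a consequence of (2) and of Theorems \ref{psp} and \ref{measurable}, applied to each $\nu$.
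\end{proof}

We can now prove the higher analogue of Theorem \ref{classical1}.

\begin{theorem}\label{correct}
Let $L(\wp(\kappa))^W$ be a $\kappa$-Solovay model over $V$, and suppose that some $\theta<\kappa$ is $({<}(\kappa^+)^W)$-supercompact in $V$. Then $L(\wp(\kappa))^W$ satisfies \textup{(A)} and \textup{(B)}. If moreover $\cof(\kappa)^V=\omega$, there is an elementary embedding
\[L(\wp(\kappa))^V\hookrightarrow L(\wp(\kappa))^W\]
fixing every subset of $\kappa$.
\end{theorem}

\begin{proof}
Let $\lambda:=(\kappa^+)^W$. It is inaccessible in $V$, so the $V_\lambda$ of $V$ is a model of \textsf{ZFC} in which $\theta$ is supercompact. In $W$, consider the family of all $\kappa$-tame extensions $V_\lambda[g]$ with $g\in W$. By Definition \ref{Solovay} and Lemma \ref{prikry}, each subset of $\kappa$ in $W$ belongs to a member of this family. Any two of the generics are coded by a single subset of $\kappa$ in $W$, so the family is directed under inclusion.\medskip

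By Theorem \ref{absoluteness}, applied in $V_\lambda$, the structures $\mathfrak S_\kappa^{V_\lambda[g]}$ form a directed elementary system. Its union has universe $\wp(\kappa)^W$ and satisfies $\chi$, so it is $\mathfrak S_\kappa^W$. Hence $L(\wp(\kappa))^W$ satisfies (A) and (B). If $\cof(\kappa)^V=\omega$, then $V_\lambda$ itself belongs to the family. So $\mathfrak S_\kappa^V\prec\mathfrak S_\kappa^W$, and Lemma \ref{sharps}(3) gives the embedding.
\end{proof}

Both conclusions apply, with no additional hypothesis, to the models obtained in \cite[Section 4.2]{DPT} from the diagonal Merimovich forcing. There $\kappa$ is the supremum of $\omega$ many $({<}\lambda)$-supercompact cardinals. We also get an answer to \cite[Question 9.3]{ST} in our setting; for the models of \cite{DPT}, parts of it were obtained in \cite{PT}.

\begin{corollary}
In the models of Theorems \ref{measurable} and \ref{correct} there is no $\kappa^+$-sequence of distinct subsets of $\kappa$, no scale at $\kappa$, no $\square_\kappa$-sequence, and no Aronszajn tree on the set $\kappa^+$ of height $\kappa^+$.
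\end{corollary}

\begin{proof}
Work in the model, and let $\mu$ be the measure on $\lambda:=\kappa^+$. Any such object is coded by a set of ordinals $X$, and $\lambda$ is measurable in the \textsf{ZFC} model $L[X,\mu]$. There, $2^\kappa<\lambda$, every coherent sequence of clubs of length $\lambda$ is threaded by a club, and every $\lambda$-tree has a cofinal branch.
\end{proof}

\section{An Application at the First Singular Cardinal}

Theorems \ref{psp} and \ref{measurable} do not require $\kappa$ to be a limit of large cardinals. For this reason, a small forcing is enough to bring them down to $\aleph_\omega$.

\begin{theorem}\label{alephomega}
If a supercompact cardinal is consistent, then it is consistent that $\aleph_\omega$ is a strong limit and $L(\wp(\aleph_\omega))$ satisfies \textup{(A)} and \textup{(B)} for $\kappa=\aleph_\omega$. In particular, $\aleph_{\omega+1}$ is measurable in $L(\wp(\aleph_\omega))$.
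\end{theorem}

\begin{proof}
By \cite{Men}, we may assume that $\theta$ is supercompact and \textsf{GCH} holds. Then $\kappa:=\theta^{+\omega}$ is a strong limit, so $K:=L(\wp(\kappa))^V$ satisfies (A) and (B). Let $g\subseteq\mathbb Q:=\Coll(\omega_1,\theta)$ be generic over $V$. The poset $\mathbb Q$ is countably closed and has size $\theta$. So in $V[g]$ the cardinal $\kappa$ is $\aleph_\omega$, it is still a strong limit, and its successor is unchanged.\medskip

We claim that $L(\wp(\kappa))^{V[g]}=K[g]$. Every subset of $\kappa$ in $V[g]$ has a name in $H(\kappa^+)^V\subseteq K$, which gives one inclusion. For the other, $g$ and $H(\kappa)^V$ belong to $H(\kappa^+)^{V[g]}$. Since $\mathbb Q$ adds no $\omega$-sequences,
\[\wp(\kappa)^V=\{x\in\wp(\kappa)^{V[g]}:x\cap\xi\in H(\kappa)^V\text{ for all }\xi<\kappa\}.\]
So $\wp(\kappa)^V$ also belongs to $L(\wp(\kappa))^{V[g]}$, and the claim follows.\medskip

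By the forcing theorem over $K$, every subset $X\in K[g]$ of $\kappa^+$ or of $\kappa^\omega$ can be written as $\bigcup_{q\in g}X_q$, with $\langle X_q:q\in\mathbb Q\rangle\in K$. Suppose that $X\subseteq\kappa^+$. By $\kappa^+$-completeness, there is a single club $C\in K$ such that each $X_q$ contains either all or none of the points of $C$ of cofinality $\omega$. The same then holds for $X$. As $\mathbb Q$ does not change which ordinals have cofinality $\omega$, the $\omega$-club filter is an ultrafilter in $K[g]$. It is normal, being the restriction of the $\omega$-club filter of $V[g]$.\medskip

Suppose that $X\subseteq\kappa^\omega$. If $|X|\le\kappa$ in $V[g]$, an enumeration of $X$ lies in $K[g]$. Otherwise some $X_q$ with $q\in g$ has size greater than $\kappa$. It then has a $\kappa$-perfect subset in $K$, which remains $\kappa$-perfect because $\kappa^\omega$ is unchanged.
\end{proof}

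\section{Open Questions}

Only strong compactness is needed for the ultrafilters $U_s$, but the Magidor models and the suitable embeddings use supercompactness.

\begin{question}
Do (A) and (B) hold at every strong limit of countable cofinality above a strongly compact cardinal?
\end{question}

Theorem \ref{correct} requires a large cardinal strictly below $\kappa$. So it leaves \cite[Question 9.2]{ST} open for the Merimovich forcing at the least $({<}\lambda)$-supercompact cardinal.

\begin{question}
Is there a $\kappa$-Solovay model in which $\kappa^+$ is not measurable?
\end{question}

Strong forcing axioms often let $\omega_2$ play the role of a supercompact cardinal. Theorem \ref{alephomega} thus suggests the following.

\begin{question}
Assume Martin's Maximum and that $\aleph_\omega$ is a strong limit. Does the Axiom of Choice fail in $L(\wp(\aleph_\omega))$?
\end{question}

\end{document}
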